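\documentclass[10pt]{article}

\usepackage[a4paper,left=2.5cm,right=2.5cm,bottom=3.5cm,top=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\CF}{\mathbf{1}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\tp}{{}^{\mathrm{t}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
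\DeclareMathOperator{\leng}{leng}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{\textbf{An elementary proof of the fundamental lemma for $\rU_n\times\rU_n$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the fundamental lemma in Liu's relative trace formula for Fourier-Jacobi periods of $\rU_n\times\rU_n$, over any non-archimedean local field. The two orbital integrals count ideals of a finite ring defined by two polynomials. Their Fourier transforms in one of the polynomials satisfy the same functional equation, and the Euclidean algorithm then shows that they are equal. The proof uses no geometry, no Weil representation and no result on smooth transfer.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}
\label{sec1}

In \cite{Liu10}, Liu extends the relative trace formula of Jacquet and Rallis \cite{JR11} to all pairs of unitary groups $\rU_n\times\rU_m$. The main result there is the fundamental lemma for $\rU_n\times\rU_n$ over local fields of characteristic $p>\max\{n,2\}$ \cite[Theorems 1.2(4) and 5.15]{Liu10}. It is deduced from an identity between numbers of lattices, which Yun \cite{Yun11} proves by geometry. In this paper, we prove both the identity and the fundamental lemma directly, with no condition on the characteristic or on the residue field.

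\medskip
\textbf{Notations.} Let $k/k'$ be an unramified quadratic extension of non-archimedean local fields, with conjugation $\tau$ and rings of integers $\fo\supset\fo'$. Let $\varpi$ be a uniformizer of $k'$, $q=|\fo'/\varpi\fo'|$, and $\val$ the valuation with $\val(\varpi)=1$. We fix $\omega$ with $\fo=\fo'\oplus\fo'\omega$, so that $\omega-\omega^\tau$ is a unit. We also fix a character $\psi$ of $k'$ which is trivial on $\fo'$ but not on $\varpi^{-1}\fo'$.

All lattices have full rank. We put $\leng(L_1:L_2)=\leng(L_1/L_0)-\leng(L_2/L_0)$, where $L_0$ is any common sublattice. Lengths are taken over $\fo'$ for $\fo'$-lattices and over $\fo$ for $\fo$-lattices. The characteristic function of a set $X$ is $\CF_X$.

\subsection{The fundamental lemma}
\label{sec1fl}

Let $n\geq1$, $\rS_n(k')=\{\zeta\in\GL_n(k)\mid\zeta\zeta^\tau=1\}$ and $\rS_n(\fo')=\rS_n(k')\cap\GL_n(\fo)$. A triple $[\zeta,x,y]\in\rS_n(k')\times\Mat_{1,n}(k')\times\Mat_{n,1}(k')$ is \emph{regular} if the characteristic polynomial of $\zeta$ is separable and $\det(x\zeta^{i+j}y)_{0\leq i,j<n}\neq0$. We write $\bT_{[\zeta,x,y]}$ for the determinant of the matrix with rows $x,x\zeta,\dots,x\zeta^{n-1}$.

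Fix hermitian matrices $\beta^+\in\GL_n(\fo)$ and $\beta^-\in\GL_n(k)$, with $\val(\det\beta^-)$ odd. Let $\rU_n^\pm$ be their unitary groups and $\rU_n^+(\fo')=\rU^+_n(k')\cap\GL_n(\fo)$. For $[\zeta^\pm,z]\in\rU_n^\pm(k')\times\Mat_{1,n}(k)$, put $z^*=(\beta^\pm)^{-1}\,\tp z^\tau$. We write $[\zeta,x,y]\leftrightarrow[\zeta^\pm,z]$ if $\zeta$ and $\zeta^\pm$ have the same characteristic polynomial and $x\zeta^iy=z(\zeta^\pm)^iz^*$ for $0\leq i<n$. The orbital integrals are
\begin{align*}
\cO([\zeta,x,y])&=\int_{\GL_n(k')}\CF_{\rS_n(\fo')}(g^{-1}\zeta g)\,\CF_{\Mat_{1,n}(\fo')}(xg)\,\CF_{\Mat_{n,1}(\fo')}(g^{-1}y)\,(-1)^{\val(\det g)}\rd g,\\
\cO([\zeta^+,z])&=\int_{\rU^+_n(k')}\CF_{\rU^+_n(\fo')}(g^{-1}\zeta^+g)\,\CF_{\Mat_{1,n}(\fo)}(zg)\rd g,
\end{align*}
where $\GL_n(\fo')$ and $\rU_n^+(\fo')$ have volume $1$.

\begin{theo}[\textbf{The fundamental lemma}]\label{theo1fl}
For every regular $[\zeta,x,y]$, we have
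\begin{align*}
\cO([\zeta,x,y])=
\begin{cases}
(-1)^{\val(\bT_{[\zeta,x,y]})}\,\cO([\zeta^+,z]) & \text{if }[\zeta,x,y]\leftrightarrow[\zeta^+,z];\\
0 & \text{if }[\zeta,x,y]\leftrightarrow[\zeta^-,z].
\end{cases}
\end{align*}
\end{theo}

The Jacquet-Rallis fundamental lemma is a special case (Remark \ref{rem3jr}). We do not consider the pairs $\rU_n\times\rU_m$ with $n-m\geq2$.

\subsection{An identity for finite rings}
\label{sec1id}

For a commutative $\fo'$-algebra $A$ of finite cardinality, put
\begin{align*}
\bM(A)=\sum_{\text{ideals }I\subset A}(-1)^{\leng_{\fo'}(A/I)},\qquad
\bN(A)=\big|\{\text{ideals }J\subset A\otimes_{\fo'}\fo\mid J=\Ann(J^\tau)\}\big|.
\end{align*}
The substance of Theorem \ref{theo1fl} is the following form of the identity in \cite[Section 2.5]{Yun11}.

\begin{theo}\label{theo1id}
Let $P,Q\in\fo'[t]$ be coprime in $k'[t]$, with $P$ monic and separable over $k'$. Then $\bM(A)=\bN(A)$ for $A=\fo'[t]/(P,Q)$.
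\end{theo}

Here is the idea. We fix $P$, of degree $n$, and regard $\bM(A)-\bN(A)$ as a function $F$ of the class of $Q$ in $k'[t]/(P)$, taking $\deg Q<n$. If the coefficient of $t^{n-1}$ in $Q$ is a unit, we exchange $P$ and $Q$, and $F$ vanishes by induction. Hence the Fourier transform $\widehat F(b)$ is invariant under translation by $\varpi^{-1}\fo'$. On the other hand, each of the two counts has an explicit Fourier transform, from which one reads off that $|\widehat F(b)|=|\Nm(b)|^{-1}|\widehat F(b^{-1})|$. Since every $b$ has a translate with $|\Nm(b)|\geq q$, the bounded function $\widehat F$ is zero.

\subsection{Relation to earlier work}
\label{sec1ew}

Yun's proof uses perverse sheaves and variants of the Hitchin fibration; see also \cite{WZ24}. Gordon's appendix to \cite{Yun11} carries the result to $p$-adic fields for large $p$, and W.~Zhang \cite{Zh21} gives a global proof by modular forms.

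The closest work, and the simplest earlier proof we know, is the local proof of Beuzart-Plessis \cite{BP21} for Lie algebras in characteristic zero. It is in the spirit of Jacquet's work on Kloosterman integrals \cite{J04}. We owe our strategy to it: induction restricts the support of the difference of the two sides, and an uncertainty principle makes the difference vanish. In particular, the exchange of $P$ and $Q$ is the counterpart of \cite[Lemma 1]{BP21}. The idea of fixing the characteristic polynomial comes from \cite{Zh14,Zh21}.

The main input of \cite{BP21} is the theorem that smooth transfer commutes with a partial Fourier transform \cite[Theorem 4.17]{Zh14}, with the constant determined in \cite{Ch19}. That theorem rests on a comparison of two kernels of Kloosterman type. It is used to show that two Weil representations of $\mathrm{SL}_2(k')$ descend to orbital integrals and agree there. The method is adapted to other comparisons in \cite{ZZh21,MW26}.

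Our contribution is to remove this input. We take the Fourier transform of the orbital integrals themselves, rather than of test functions. Then no kernels have to be compared: each side satisfies the same scalar functional equation, term by term (Proposition \ref{prop2fe}). A supremum argument (Lemma \ref{lem2up}) replaces the action of $\mathrm{SL}_2$. Apart from basic commutative algebra and integration on local fields, we use only the surjectivity of $\Tr:\fo\to\fo'$ and $\Nm:\fo^\times\to\fo'^\times$, and the injectivity of the Fourier transform on $L^1$.

\medskip
The paper is arranged as follows. In Section \ref{sec2}, we prove Theorem \ref{theo1id}. In Section \ref{sec3}, we deduce Theorem \ref{theo1fl}. This step is essentially that of \cite[Section 2]{Yun11} and \cite[Section 5.5]{Liu10}, and we give it in full. The appendix proves two classical facts on hermitian lattices.

\section{Counting functions and their Fourier transforms}
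\label{sec2}

\subsection{Counting functions}
\label{sec2cf}

Let $P\in\fo'[t]$ be monic of degree $n\geq1$ and separable over $k'$. Put
\begin{align*}
R'=\fo'[t]/(P),\qquad K'=k'[t]/(P),\qquad R=\fo[t]/(P),\qquad K=k[t]/(P),
\end{align*}
and let $\tau$ act on $K$ through the coefficients. For $b\in K'^\times$, put $d(b)=\val(\Nm_{K'/k'}b)$. Thus $\leng(L:bL)=d(b)$ for every $\fo'$-lattice $L\subset K'$ and every $\fo$-lattice $L\subset K$.

Let $\lambda:K\to k$ be the coefficient of $t^{n-1}$ in the basis $1,t,\dots,t^{n-1}$. The integral matrix $(\lambda(t^{i+j}))_{0\leq i,j<n}$ has entries $1$ on the antidiagonal and $0$ above it, so it is unimodular. Hence, for $b\in K'$ and $u\in K$,
\begin{align}\label{2dual}
\lambda(bR')\subset\fo'\iff b\in R';\qquad\lambda(uR)\subset\fo\iff u\in R.
\end{align}
Each $c\in K'^\times$ gives a non-degenerate hermitian form $h_c(u,v)=\lambda(cuv^\tau)$ on $K$.

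\begin{defn}
For $c\in K'^\times$, we put
\begin{align*}
M(c)=\sum_{c\in I\subset R'}(-1)^{\leng(R':I)},\qquad
N(c)=\big|\{L\mid 1\in L,\ L\text{ is self-dual for }h_c\}\big|.
\end{align*}
Here and in the rest of this section, $I$ runs over $R'$-stable lattices in $K'$, and $L$ over $R$-stable lattices in $K$.
\end{defn}

\begin{lem}\label{lem2ring}
If $c\notin R'$, then $M(c)=N(c)=0$. If $c\in R'$, then $M(c)=\bM(R'/cR')$ and $N(c)=\bN(R'/cR')$. In particular, $M$ and $N$ are invariant under $R'^\times$, hence locally constant on $K'^\times$.
\end{lem}
\begin{proof}
This is clear for $M$. By \eqref{2dual}, the dual of $L$ for $h_c$ is $\{u\mid cuL^\tau\subset R\}$. So a self-dual $L$ containing $1$ satisfies $R\subset L\subset c^{-1}R$, which forces $c\in R'$. For $c\in R'$, duality preserves the set of $L$ between $R$ and $c^{-1}R$, and $L\mapsto J=cL/cR$ identifies this set with the set of ideals of $R/cR$. The condition $cuL^\tau\subset R$ reads $(cu)(cL)^\tau\subset cR$, so the dual of $L$ corresponds to $\Ann(J^\tau)$.
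\end{proof}

We give $K'$ the additive Haar measure with $\vol(R')=1$, and $K$ any additive Haar measure. In both algebras, the non-invertible elements form a null set.

\begin{lem}\label{lem2int}
The number $\nu(c)$ of ideals of $R$ containing $c$ is an integrable function of $c\in R'\cap K'^\times$.
\end{lem}
\begin{proof}
The algebra $K$ is a product of at most $n$ fields. Let $\widetilde R$ be the product of their valuation rings, and choose $e$ with $\varpi^e\widetilde R\subset R$. An ideal $J\ni c$ of $R$ generates an ideal $\widetilde J\ni c$ of $\widetilde R$. As $\leng(\widetilde R:c\widetilde R)=d(c)$, there are at most $(1+d(c))^n$ choices for $\widetilde J$. Moreover, $\varpi^e\widetilde J\subset J\subset\widetilde J$ and $|\widetilde J/\varpi^e\widetilde J|=q^{2ne}$. Hence $\nu(c)$ is at most a constant times $(1+d(c))^n$. Now $d(c)$ is a linear combination of the valuations of $c$ in the field factors of $K'$, and on the ring of integers of a local field every power of the valuation is integrable.
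\end{proof}

The maps $I\mapsto I\otimes\fo$ and $L\mapsto cL$ show that $\nu(c)$ bounds both the number of terms in $M(c)$ and the number $N(c)$. So $M$ and $N$ are integrable on $K'$, and we may interchange the sums and integrals below.

\subsection{Functional equations}
\label{sec2fe}

For $F\in L^1(K')$ and $b\in K'$, put $\widehat F(b)=\int_{K'}F(c)\psi(\lambda(bc))\rd c$.

\begin{prop}\label{prop2fe}
Both $F=M$ and $F=N$ satisfy
\begin{align}\label{2fe}
\widehat F(b)=(-q)^{d(b)}\,\widehat F(b^{-1}),\qquad b\in K'^\times.
\end{align}
\end{prop}
\begin{proof}
\textbf{Case 1: $F=M$.} By \eqref{2dual}, the integral of $\psi(\lambda(bc))$ over $c\in I$ is $\vol(I)=q^{-\leng(R':I)}$ if $bI\subset R'$, and is $0$ otherwise. Therefore
\begin{align*}
\widehat M(b)=\sum_{I\subset R'\cap b^{-1}R'}(-q)^{-\leng(R':I)}.
\end{align*}
The map $I\mapsto bI$ is a bijection from the index set for $b$ to the index set for $b^{-1}$, and it adds $d(b)$ to $\leng(R':I)$. This gives \eqref{2fe}.

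\medskip
\textbf{Case 2: $F=N$.} Let $C_L$ be the open set of $c\in K'^\times$ such that $L$ is self-dual for $h_c$. Besides the vector $1\in L$, we mark a second vector $u\in L$. That is, we consider
\begin{align*}
Y=\{(L,c,u)\mid c\in C_L,\ u\in K^\times,\ 1\in L,\ u\in L\},
\end{align*}
with the measure $\vol(L)^{-1}\rd c\rd u$ on the part indexed by $L$. Integrating out $u$, we see that $Y$ has finite measure $\int_{K'}N$, and that $\widehat N(b)=\int_Y\psi(\lambda(bc))$.

Since $h_{cuu^\tau}(u^{-1}v,u^{-1}w)=h_c(v,w)$, we can exchange the two marked vectors: the map
\begin{align*}
(L,c,u)\longmapsto(u^{-1}L,\ cuu^\tau,\ u^{-1})
\end{align*}
is an involution of $Y$. It preserves the measure. Indeed, $|u|:=q^{-d(uu^\tau)}$ is the modulus of multiplication by $u$ on $K$, and also of multiplication by $uu^\tau$ on $K'$. So the three substitutions multiply $\vol(L)^{-1}$, $\mathrm{d}c$ and $\mathrm{d}u$ by $|u|$, $|u|$ and $|u|^{-2}$, respectively. It follows that
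\begin{align*}
\widehat N(b)=\int_Y\psi(\lambda(bcuu^\tau))=\sum_{L\ni1}\int_{C_L}\left(\frac{1}{\vol(L)}\int_L\psi(h_{bc}(u,u))\rd u\right)\rd c.
\end{align*}
The inner integral is a Gauss integral. For $c\in C_L$, the dual of $L$ for $h_{bc}$ is $b^{-1}L$, so Lemma \ref{lem4}(2) gives
\begin{align*}
\widehat N(b)=\sum_{L\ni1}\vol(C_L)\,(-q)^{-\leng(L:L\cap b^{-1}L)}.
\end{align*}
Each term of this sum satisfies \eqref{2fe}, because
\[
\leng(L:L\cap bL)=\leng(L:bL)+\leng(bL:L\cap bL)=d(b)+\leng(L:L\cap b^{-1}L).\qedhere
\]
\end{proof}

\begin{rem}
Passing from integrals over the fibres of a quadratic map to Gauss integrals by a Fourier transform is a classical device \cite{We65}. One can view \eqref{2fe} as invariance under the Weyl element in a principal series of $\mathrm{SL}_2(K')$, where that element acts by a change of variable. In \cite{BP21}, it acts on the orbital integrals by an integral operator.
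\end{rem}

\subsection{Proof of the identity}
\label{sec2pf}

\begin{lem}\label{lem2tr}
For every $b\in K'$, there exists $a\in\varpi^{-1}\fo'$ such that $a+b\in K'^\times$ and $d(a+b)<0$.
\end{lem}
\begin{proof}
The function $f(a)=\Nm_{K'/k'}(a+b)$ is a monic polynomial of degree $n$ in $a\in k'$. For distinct $a_0,\dots,a_n$, Lagrange interpolation gives
\begin{align*}
1=\sum_{i=0}^n\frac{f(a_i)}{\prod_{j\neq i}(a_i-a_j)}.
\end{align*}
Some term has valuation $\leq0$, so it suffices to choose the $a_i\in\varpi^{-1}\fo'$ such that all denominators have negative valuation. Write $i=\sum_r\epsilon_r2^r$ with $\epsilon_r\in\{0,1\}$, and take $a_i=\sum_r\epsilon_r\varpi^{r-1}$. Then $\val(a_i-a_j)=v_2(i-j)-1$, where $v_2$ is the $2$-adic valuation on $\mathbb{Z}$. So the $i$-th denominator has valuation $v_2(i!\,(n-i)!)-n\leq v_2(n!)-n<0$.
\end{proof}

\begin{lem}\label{lem2up}
Suppose that $F\in L^1(K')$ satisfies \eqref{2fe} and vanishes almost everywhere outside $\{c\mid\lambda(c)\in\varpi\fo'\}$. Then $F=0$ almost everywhere.
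\end{lem}
\begin{proof}
The function $\widehat F$ is bounded. By the condition on the support, it is invariant under translation by $\varpi^{-1}\fo'$. Given $b\in K'$, choose $a$ as in Lemma \ref{lem2tr}. Then
\begin{align*}
|\widehat F(b)|=|\widehat F(a+b)|=q^{d(a+b)}\,|\widehat F((a+b)^{-1})|\leq q^{-1}\sup|\widehat F|.
\end{align*}
Hence $\widehat F=0$. As the pairing $\lambda(bc)$ is non-degenerate, $F=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1id}]
We use induction on $n=\deg P$. If $n=0$, then $A=0$ and both sides equal $1$. Let $n\geq1$ and $F=M-N$, which vanishes outside $R'$.

Let $c\in R'\cap K'^\times$ be such that $\lambda(c)$ is a unit. Then $c/\lambda(c)$ is the class of a monic polynomial $P_1\in\fo'[t]$ of degree $n-1$, prime to $P$ in $k'[t]$, and
\begin{align*}
R'/cR'=\fo'[t]/(P_1,P).
\end{align*}
For almost all such $c$, the polynomial $P_1$ is separable, since its discriminant is a nonzero polynomial in its coefficients. For these $c$, Lemma \ref{lem2ring} and the induction hypothesis for the pair $(P_1,P)$ give $F(c)=0$.

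By Proposition \ref{prop2fe} and Lemma \ref{lem2up}, $F=0$ almost everywhere. Since $F$ is locally constant on $K'^\times$,
\begin{align}\label{2id}
M(c)=N(c)\qquad\text{for all }c\in K'^\times.
\end{align}
Taking for $c$ the class of $Q$ finishes the proof, by Lemma \ref{lem2ring}.
\end{proof}

\section{Proof of the fundamental lemma}
\label{sec3}

\subsection{Orbital integrals and lattices}
\label{sec3ol}

Let $[\zeta,x,y]$ be regular. If the characteristic polynomial of $\zeta$ is not in $\fo[t]$, then all integrands in Theorem \ref{theo1fl} vanish. So we assume that it is in $\fo[t]$.

We now write $K=k[\zeta]$ and $R=\fo[\zeta]$, as subalgebras of $\Mat_{n,n}(k)$. The algebra $K$ is \'etale of dimension $n$. Since $\det\zeta$ has norm $1$, it is a unit, and hence $\zeta^\tau=\zeta^{-1}\in R$. Thus $\tau$, acting on matrix entries, preserves $K$ and $R$. Let $K'$ and $R'$ be the fixed subrings. Every $u\in K$ is uniquely $u_0+\omega u_1$ with $u_0,u_1\in K'$, where $u_1=(u-u^\tau)/(\omega-\omega^\tau)$. This shows that $K=K'\otimes_{k'}k$ and $R=R'\otimes_{\fo'}\fo$.

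The linear form $\ell(u)=xuy$ on $K$ commutes with $\tau$, and the pairing $\ell(uv)$ is non-degenerate by regularity. Put $R'^\vee=\{u\in K'\mid\ell(uR')\subset\fo'\}$ and
\begin{align*}
M_\ell=\sum_{R'\subset\Lambda\subset R'^\vee}(-1)^{\leng(R'^\vee:\Lambda)},\qquad
N_\ell=\big|\{L\mid1\in L,\ L\text{ is self-dual for }\ell(uv^\tau)\}\big|,
\end{align*}
where $\Lambda$ runs over $R'$-stable lattices in $K'$, and $L$ over $R$-stable lattices in $K$.

\begin{prop}\label{prop3count}
(1) We have $\cO([\zeta,x,y])=(-1)^{\val(\bT_{[\zeta,x,y]})}M_\ell$.\\
(2) If $[\zeta,x,y]\leftrightarrow[\zeta^+,z]$, then $N_\ell=\cO([\zeta^+,z])$. If $[\zeta,x,y]\leftrightarrow[\zeta^-,z]$, then $N_\ell=0$.
\end{prop}
\begin{proof}
(1) By non-degeneracy, $u\mapsto uy$ is injective, hence an isomorphism $K'\to k'^n$. So the relation $\Lambda y=g\fo'^n$ identifies cosets $g\GL_n(\fo')$ with lattices $\Lambda\subset K'$. The three characteristic functions in the integral say that $\Lambda\otimes\fo$ is stable under $\zeta$, that $\ell(\Lambda)\subset\fo'$, and that $1\in\Lambda$. Together they say that $\Lambda$ is $R'$-stable and $R'\subset\Lambda\subset R'^\vee$. For the sign, note that
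\begin{align*}
(R'^\vee\otimes\fo)\,y=\{w\in k^n\mid x\zeta^iw\in\fo\text{ for }0\leq i<n\},
\end{align*}
so that $\leng(R'^\vee:\Lambda)=\val(\bT_{[\zeta,x,y]})+\val(\det g)$.

(2) Give $k^n$ the form $\langle w_1,w_2\rangle=\tp w_2^\tau\beta^\pm w_1$, so that $zw=\langle w,z^*\rangle$. By the matching, there is a $k$-algebra homomorphism $\rho:K\to\Mat_{n,n}(k)$ with $\rho(\zeta)=\zeta^\pm$, and $\ell(u)=z\rho(u)z^*$. As $\zeta^\pm$ is unitary, the adjoint of $\rho(v)$ is $\rho(v^\tau)$. Hence
\begin{align*}
\langle\rho(u)z^*,\rho(v)z^*\rangle=\ell(uv^\tau),
\end{align*}
and $u\mapsto\rho(u)z^*$ is an isometry of $K$ onto $k^n$. Thus $N_\ell$ counts the self-dual lattices in $k^n$ which contain $z^*$ and are stable under $\zeta^\pm$.

For $\beta^-$ there is no self-dual lattice, because $\val(\det\beta^-)$ is odd. For $\beta^+$, Lemma \ref{lem4}(1) shows that the self-dual lattices are the $g\fo^n$ with $g\in\rU_n^+(k')/\rU_n^+(\fo')$. Such a lattice is stable under $\zeta^+$ if and only if $g^{-1}\zeta^+g\in\rU_n^+(\fo')$. Being self-dual, it contains $z^*$ if and only if $zg$ is integral.
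\end{proof}

\subsection{The Cayley transform}
\label{sec3ct}

The ring $R'$ is finite over $\fo'$, hence a product of local rings.

\begin{lem}\label{lem3cayley}
Every local factor $R'_1$ of $R'$ is isomorphic to $\fo'[t]/(P)$ for some monic $P$ which is separable over $k'$.
\end{lem}
\begin{proof}
The ring $R_1=R_1'\otimes\fo$ has at most two maximal ideals, and is generated over $\fo$ by the image $\zeta_1$ of $\zeta$. The three elements $1$, $\omega/\omega^\tau$, $(1+\omega)/(1+\omega^\tau)$ have norm $1$ and are distinct modulo $\varpi$. So for one of them, say $\varepsilon$, the element $\zeta_1-\varepsilon$ is a unit of $R_1$. Put
\begin{align*}
\theta=\frac{\omega\zeta_1-\omega^\tau\varepsilon}{\zeta_1-\varepsilon}=\omega+\frac{(\omega-\omega^\tau)\varepsilon}{\zeta_1-\varepsilon}.
\end{align*}
Since $\zeta_1^\tau=\zeta_1^{-1}$ and $\varepsilon^\tau=\varepsilon^{-1}$, the first expression shows that $\theta^\tau=\theta$. By the second, $\fo[\theta]$ contains the unit $(\zeta_1-\varepsilon)^{-1}$ of $R_1$, hence also its inverse, by the Cayley-Hamilton theorem. So $R_1=\fo[\theta]$, and taking $\tau$-invariants gives $R_1'=\fo'[\theta]$. We take for $P$ the characteristic polynomial of $\theta$ on $R_1'$. It is separable because $K'$ is \'etale.
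\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1fl}]
By Proposition \ref{prop3count}, we have to show that $M_\ell=N_\ell$. The idempotents of $R'$ decompose every $\Lambda$ and every $L$ into orthogonal direct sums. So $M_\ell$ and $N_\ell$ are the products of the corresponding numbers for the local factors of $R'$. By Lemma \ref{lem3cayley}, we may therefore replace $R'$ by a ring $\fo'[t]/(P)$ as in Section \ref{sec2}.

The pairings $\ell(uv)$ and $\lambda(uv)$ are non-degenerate, so $\ell(u)=\lambda(cu)$ for some $c\in K'^\times$. Then $N_\ell=N(c)$. By \eqref{2dual} we have $R'^\vee=c^{-1}R'$, and the substitution $I=c\Lambda$ gives $M_\ell=M(c)$. The theorem follows from \eqref{2id}.
\end{proof}

\begin{rem}\label{rem3jr}
Let $e$ be the last standard basis vector. Take $y=e$, $x=z=\tp e$ and $\beta^\pm$ of the form $\mathrm{diag}(\beta_1^\pm,1)$. The lattices in $k'^n$ which contain $e$ and on which $\tp e$ is integral are the $\Lambda_1\oplus\fo'e$ with $\Lambda_1\subset k'^{n-1}$. The self-dual lattices in $k^n$ containing $e$ are the $L_1\oplus\fo e$ with $L_1\subset k^{n-1}$ self-dual. So the two integrals become orbital integrals for $\GL_{n-1}(k')$ and $\rU^+_{n-1}(k')$. Theorem \ref{theo1fl} then gives the group version of the Jacquet-Rallis fundamental lemma (cf.\ \cite[Theorem 1.2(2)]{Liu10}), again in every characteristic.
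\end{rem}

\section{Appendix: Hermitian lattices and Gauss integrals}
\label{sec4}

The following facts are classical; for (1), see \cite{Jb62}. We include their proofs, which do not depend on the rest of the paper.

\begin{lem}\label{lem4}
Let $h$ be a non-degenerate hermitian form on a finite dimensional $k$-vector space. Let $L$ be an $\fo$-lattice and $L^\vee=\{u\mid h(u,L)\subset\fo\}$ its dual.\\
(1) The lattice $L$ has an orthogonal basis. If $L=L^\vee$, it has an orthonormal basis.\\
(2) We have
\begin{align*}
\frac{1}{\vol(L)}\int_L\psi(h(u,u))\rd u=(-q)^{-\leng(L:L\cap L^\vee)}.
\end{align*}
\end{lem}
\begin{proof}
(1) If $L\neq0$, the values of $h$ on $L\times L$ form a fractional ideal $\varpi^m\fo$. Since $\Tr(\fo)=\fo'$ and
\begin{align*}
\Tr h(u,v)=h(u+v,u+v)-h(u,u)-h(v,v),
\end{align*}
some $e\in L$ has $\val h(e,e)=m$. Then $L=\fo e\oplus(L\cap e^\perp)$, and we conclude by induction on the rank. If $L=L^\vee$, the diagonal values are units of $\fo'$, hence norms, and we can rescale them to $1$.

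(2) Both sides are multiplicative in orthogonal sums. By (1), it suffices to show that the mean $G(a)$ of $\psi(auu^\tau)$ over $u\in\fo$ is $(-q)^{\min\{0,\val a\}}$ for $a\in k'^\times$. This is clear if $\val a\geq0$.

On the residue field of $k$, the norm takes the value $0$ once and each nonzero value in $\fo'/\varpi\fo'$ exactly $q+1$ times. So if $\val a=-1$, then $G(a)=q^{-2}(1-(q+1))=-q^{-1}$.

Finally, let $\val a\leq-2$. The norm is a surjective homomorphism $\fo^\times\to\fo'^\times$, and $\int_{\fo'^\times}\psi(as)\rd s=0$. So the units contribute $0$, and $G(a)=q^{-2}G(\varpi^2a)$. The formula follows by induction.
\end{proof}

\end{document}
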